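\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ls}{\lesssim}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dt}{\frac{d}{dt}}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{Global existence and large-time behavior for spherically symmetric flow of a polytropic gas with temperature-dependent viscosity and large initial data}
\author{Claude}
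\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study spherically symmetric flow of a viscous, heat-conducting ideal gas outside a ball in $\R^n$, $n\ge1$. The viscosity and the heat conductivity depend on the temperature $\theta$. For instance, they may be multiples of $\theta^\alpha$ for any $\alpha\in[0,1/2]$, a range that runs from constant coefficients to the hard-sphere law. For arbitrarily large $H^1$ data we prove that the solution is global, that density and temperature stay between positive constants, and that the solution tends uniformly to equilibrium. Earlier large-data results for such viscosities, even for $n=1$, need a parameter that is small in terms of the data. The key step is to bound the density by means of two-point functionals in the Lagrangian coordinates.
\end{abstract}

\section{Introduction}

We consider an ideal polytropic gas in the exterior domain $\{\xi\in\R^n:|\xi|>1\}$. Its density $\rho$, velocity $\mathbf u$ and temperature $\theta$ satisfy
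\be\label{euler}
\begin{cases}
\rho_t+\dv(\rho\mathbf u)=0,\\
\rho(\mathbf u_t+\mathbf u\cdot\nabla\mathbf u)+R\nabla(\rho\theta)=\dv(2\mu\mathbb D)+\nabla(\lambda\dv\mathbf u),\\
c_v\rho(\theta_t+\mathbf u\cdot\nabla\theta)+R\rho\theta\dv\mathbf u=\dv(\kappa\nabla\theta)+\lambda(\dv\mathbf u)^2+2\mu\,\mathbb D:\mathbb D.
\end{cases}
\ee
Here $R,c_v$ are positive constants, $\mathbb D$ is the symmetric part of $\nabla\mathbf u$, and $\mu,\lambda,\kappa$ are smooth functions of $\theta>0$. The boundary is at rest and thermally insulated. We write $\beta=2\mu+\lambda$.

For a spherically symmetric flow let $r=|\xi|$, $\mathbf u=u\,\xi/r$ and $v=1/\rho$. The mass coordinate $x=\int_1^r\rho\,y^{n-1}dy$ ranges over $\Omega=(0,\infty)$, and in the variables $(x,t)$
\[
r^n=1+n\int_0^xv\,dy,\qquad r_t=u .
\]
We use the abbreviations
\[
a=r^{n-1},\quad \partial_r=\frac av\,\partial_x,\quad e=(n-1)\frac ur,\quad d=u_r+e,\quad p=\frac{R\theta}v,\quad \sigma=\beta d-p .
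\]
Then \eqref{euler} becomes
\be\label{eq}
\begin{aligned}
&v_t=(au)_x=vd,\\
&u_t=a\sigma_x-2ae\mu_x,\\
&c_v\theta_t=(a\kappa\theta_r)_x+S,\qquad S=v\big(\cQ(d,e)-pd\big),
\end{aligned}
\ee
where $\cQ(d,e)=\beta d^2-4\mu de+\frac{2n}{n-1}\mu e^2$. The case $n=1$ describes plane flow on a half-line; there $e=0$ and $\cQ=\beta d^2$. The initial, boundary and far-field conditions are
\be\label{ibc}
(v,u,\theta)|_{t=0}=(v_0,u_0,\theta_0),\qquad u(0,t)=\theta_x(0,t)=0,\qquad \lim_{x\to\infty}(v,u,\theta)=(1,0,1).
\ee
Let $\cH$ be the space of $\phi\in L^2(\Omega)$ with $(1+x)^{(n-1)/n}\phi_x\in L^2(\Omega)$. We assume
\be\label{data}
v_0-1,\ u_0,\ \theta_0-1\in\cH,\qquad \inf v_0>0,\qquad\inf\theta_0>0,\qquad u_0(0)=0 .
\ee
A solution on $[0,T]$ is called \emph{strong} if $v$ and $\theta$ have positive lower bounds, $v-1,u,\theta-1\in C([0,T];\cH)$, and $u_t,\theta_t,u_{rr},\theta_{rr}\in L^2(\Omega\times(0,T))$.

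The large-data theory for constant coefficients began with Kazhikhov--Shelukhin \cite{KS} in one dimension. On unbounded intervals, the time-independent bounds are due to Jiang \cite{J2} for $v$ and to Li--Liang \cite{LL} for $\theta$. In exterior domains, Jiang \cite{J1} proved global existence, Nakamura--Nishibata \cite{NN} proved stability for $n\ge3$, and Liang \cite{L} treated every $n\ge2$.

\begin{theorem}[Constant coefficients, \cite{J1,L}]\label{t1}
Let $n\ge2$, and let $\mu,\lambda,\kappa$ be constants with $\mu,\,2\mu+n\lambda,\,\kappa>0$. Under \eqref{data}, the problem \eqref{eq}--\eqref{ibc} has a unique global solution, and it satisfies \eqref{a2}--\eqref{a3} below.
\end{theorem}

In kinetic theory the coefficients are not constant. The Chapman--Enskog expansion gives $\mu,\kappa\propto\theta^\alpha$, with $\alpha=1/2$ for hard spheres \cite{CC}. A temperature-dependent $\kappa$ can be handled as long as the viscosity is constant; see \cite{JK,PZ,LX}. When the viscosity depends on $\theta$, the known strong-solution results contain a parameter that is restricted in terms of the data. The adiabatic exponent is close to $1$ in \cite{LYZZ}, and in \cite{WW} for symmetric flows in an annulus. The boundary temperature is large in \cite{LLS}. The exponent $\alpha$ is small in \cite{WZ,SZZ,WZh}. The closest result is that of Wang--Zhang \cite{WZh}, who treat $n=1$, $H^1$ data, and $0\le\alpha\le\varepsilon_0$ with $\varepsilon_0$ depending on the data. To our knowledge, no fixed $\alpha>0$ has been treated for all large data, even for $n=1$.

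In this paper we remove such restrictions for the coefficients that satisfy the following conditions.
\begin{itemize}
\item[(H1)] $\beta$ is positive and nondecreasing. The ratios of $\mu$, $2\mu+n\lambda$ and $\kappa$ to $\beta$ lie between two positive constants, and $\theta|\mu'|+\theta|\beta'|+\theta^2|\beta''|\le C\beta$.
\item[(H2)] With $g_\infty=\lim_{\theta\to\infty}1/\beta$ and $\gamma=1/\beta-g_\infty$, there is $\eta\in(0,1/2]$ such that
\[
\gamma+\theta|\gamma'|+\theta^2|\gamma''|\le C(\theta^{-1/2}+\theta^{-\eta}).
\]
\end{itemize}
Both conditions hold if $\bar\mu,\ 2\bar\mu+n\bar\lambda,\ \bar\kappa>0$ and
\be\label{ex}
(\mu,\lambda,\kappa)=(\bar\mu,\bar\lambda,\bar\kappa)\,\theta^{\alpha}(1+\theta)^{\alpha'},\qquad 0\le\alpha\le\tfrac12,\quad\alpha'\ge0 .
\ee

The difficulty is the bound on $v$. The representation formula of \cite{KS} involves $\int\sigma/\beta\,dt$, whereas the momentum equation controls only $\int\sigma\,dt$. Our main observation is that \emph{the oscillation of $\int\sigma/\beta\,dt$ over a very short mass interval is controlled by the dissipation, with a constant independent of the length of the interval}, provided that $v$ varies by a bounded factor on intervals of that length. The dissipation is integrable in time, so it is small near the end of the life span, and a continuity argument closes. The estimate comes from functionals of two points that behave like $(u(x)-u(y))/\beta$ near the diagonal. The first of them, in Lemma \ref{lbony}, is modelled on the interaction functional of Bony \cite{B} and Cercignani \cite{Ce} in kinetic theory. From \cite{L,LL} we take the use of the finite measure of the set where the flow is far from equilibrium.

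Our main result is the following.

\begin{theorem}[Global existence and large-time behavior]\label{t2}
Let $n\ge1$, and assume {\rm(H1)}, {\rm(H2)} and \eqref{data}. Then \eqref{eq}--\eqref{ibc} has a unique global strong solution. It satisfies
\be\label{a2}
\begin{aligned}
\sup_{t\ge0}\Big(\|(v-1,u,\theta-1)\|_{L^2(\Omega)}&+\|r^{n-1}(v_x,u_x,\theta_x)\|_{L^2(\Omega)}\Big)\\
&+\int_0^\infty\|r^{2(n-1)}(u_{xx},\theta_{xx})\|^2_{L^2(\Omega)}dt\le C
\end{aligned}
\ee
and
\be\label{a1}
C^{-1}\le v(x,t),\ \theta(x,t)\le C\qquad\text{on }\overline\Omega\times[0,\infty),
\ee
where $C$ depends only on $n,R,c_v$, the functions $\mu,\lambda,\kappa$ and the initial data. Moreover,
\be\label{a3}
\lim_{t\to\infty}\|(v-1,u,\theta-1)(\cdot,t)\|_{C(\overline\Omega)}=0 .
\ee
\end{theorem}

\begin{remark}
Theorem \ref{t1} is the case $\alpha=\alpha'=0$ of \eqref{ex}. For $n=1$ the theorem covers the hard-sphere gas, and the same proof applies to the Cauchy problem on $\R$. For $n\ge2$ we need $2\mu+n\lambda>0$, as in Theorem \ref{t1}. We also need $\kappa$ to be comparable to the viscosity, which \cite{LX,WZh} do not. The constant $C$ is not explicit, and we do not claim that it depends on the data only through their norms.
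\end{remark}

\begin{remark}
The pure powers $\theta^\alpha$ with $\alpha>1/2$ violate {\rm(H2)} near $\theta=0$, and we do not settle them. For these laws the theorem gives an alternative: either $\inf\theta=0$ over the life span of the solution, or the solution is global and satisfies \eqref{a2}--\eqref{a3}. Indeed, if $\theta\ge\theta_*>0$, the coefficients can be changed on $(0,\theta_*)$ so that {\rm(H1)} and {\rm(H2)} hold.
\end{remark}

We write $X\ls Y$ for $X\le CY$, and $X\approx Y$ for $X\ls Y\ls X$. The constants $C,c>0$ may depend on the quantities listed in Theorem \ref{t2}, but never on time. Integrals without indicated domain are taken over $\Omega$ with respect to $dx$. The norms of $L^2(\Omega)$ and $L^q(\Omega)$ are $\|\cdot\|$ and $\|\cdot\|_q$.

Section 2 collects preliminary facts. Sections 3 and 4 give the bounds on $v$ and on $\theta$. Section 5 estimates the derivatives, and Section 6 concludes the proof.

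\section{Preliminaries}

Conditions (H1) and (H2) imply
\be\label{coef}
\beta(2\theta)\approx\beta(\theta),\qquad \min\{1,\sqrt\theta\}\ls\beta\ls(1+\theta)^C,\qquad 0\le\gamma\le1/\beta,\qquad \cQ(d,e)\approx\beta(d^2+e^2).
\ee
With $\Sigma=\beta u_r+\lambda e-p$ and $E=c_v\theta+u^2/2$, the equations \eqref{eq} give
\be\label{cons}
u_t=(a\Sigma)_x+f_0,\quad |f_0|\ls v(\beta|u_r|+\beta|u|+p),\qquad E_t=\big(a(\kappa\theta_r+\Sigma u)\big)_x,
\ee
where $f_0=-(n-1)r^{-1}v(2\mu u/r+\lambda d-p)$. We sometimes extend the solution to $x\in\R$ by reflection. Then $u,f_0,\theta_r$ are odd and $v,\theta,r,u_r,e,d,\sigma,S$ are even. By \eqref{ibc}, the equations \eqref{eq} and \eqref{cons} hold across $x=0$.

\begin{lemma}\label{lloc}
There is a unique strong solution on an interval $[0,T]$, where $T>0$ depends on the data only through the norms and the infima in \eqref{data}.
\end{lemma}
\pf Take $z=r(x,0)$ as the space variable, and use Sobolev spaces on $(1,\infty)$ with weight $z^{n-1}$. Then $\cH=H^1$. Let $u,\theta-1\in X_T=H^1(0,T;L^2)\cap L^2(0,T;H^2)$ have the prescribed initial and boundary values, and put $r=z+\int_0^tu\,d\tau$, $v=v_0(r/z)^{n-1}r_z$. With $\Delta$ the radial Laplacian, the last two equations of \eqref{eq} read
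\[
u_t-v_0\beta(\theta_0)\Delta u=N_1,\qquad c_v\theta_t-v_0\kappa(\theta_0)\Delta\theta=N_2 .
\]
The spatial operators on the left are self-adjoint and nonnegative in equivalent weighted $L^2$ spaces, so they have maximal $L^2$ regularity. On bounded subsets of $X_T$,
\[
\|(r_z-1,v-v_0)\|_{L^\infty_tH^1}+\|\theta-\theta_0\|_{L^\infty}+\|(u_z,\theta_z)\|_{L^2_tL^\infty}\ls T^{1/4}.
\]
The second derivatives of $u$ and $\theta$ enter $N_1,N_2$ with coefficients of size $T^{1/4}$. Every other term is a bounded coefficient times $u$, times a first derivative of $(v,u,\theta,r_z)$, or times the product of such a derivative with $u_z$ or $\theta_z$. Hence $(N_1,N_2)$ has norm and Lipschitz constant $O(T^{1/4})$ in $L^2_tL^2$, and the contraction principle applies. \eop

From now on $(v,u,\theta)$ is the strong solution on its maximal interval $[0,T^*)$, where $T^*\le\infty$. The differential identities below hold for almost every $t$ and are justified by the usual regularization. Put
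\[
\cD=v\beta\Big(\frac{d^2+e^2}\theta+\frac{\theta_r^2}{\theta^2}\Big),\qquad
\cF=v\beta\Big(\frac{(\sigma/\beta)^2+e^2}\theta+\frac{\theta_r^2}{\theta^2}\Big),\qquad P=\frac p\beta,\qquad D(t)=\int\cD .
\]
Directly from the definitions and (H1),
\be\label{pw}
\begin{gathered}
d=\frac\sigma\beta+P,\qquad |d|+|e|\ls(\cD P)^{1/2},\qquad \cF\ls\cD+P,\qquad
\frac{|u_x|}{\sqrt\theta}+\frac{|\theta_x|}\theta\ls\frac1a\Big(\frac{v\cD}\beta\Big)^{1/2},\\
\frac{|\sigma|}{\sqrt\theta}+\frac{\kappa|\theta_r|}\theta\ls\Big(\frac{\beta\cF}v\Big)^{1/2},\qquad
\frac{|ae\mu_x|}{\sqrt\theta}+\frac{|S|}\theta\ls(\cF\cD)^{1/2}.
\end{gathered}
\ee

Multiplying the equations \eqref{eq} by $R(1-1/v)$, $u$ and $1-1/\theta$ gives the entropy estimate
\be\label{ent}
\sup_{t<T^*}\int\Big(R(v-\ln v-1)+\frac{u^2}2+c_v(\theta-\ln\theta-1)\Big)+\int_0^{T^*}D\,dt\le C .
\ee
By Jensen's inequality, for every $h>0$,
\be\label{jen}
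C(h)^{-1}\le\frac1h\int_x^{x+h}v\,dy\le C(h),\qquad\int_x^{x+1}\theta\,dy\ls1,\qquad r^n\approx1+x .
\ee
Let $\Omega_*(t)=\{x\in\Omega:|u|+|\ln\theta|>1/4\}$ and $\theta_M(t)=\sup_x\theta(x,t)$.

\begin{lemma}\label{lbad}
If $\Omega_*(t)\ne\emptyset$, then $D(t)\ge c$. Moreover,
\be\label{bad}
\int_{\Omega_*(t)}(1+v+\theta+u^2)\ls\min\{1,D\},\qquad\beta(\theta_M)\ls1+D,\qquad\int_{\Omega_*(t)}v\beta\ls D .
\ee
\end{lemma}
\pf By \eqref{ent}, the integral of $1+v+\theta+u^2$ over $\{|u|+|\ln\theta|\ge1/8\}$ is bounded. If $\Omega_*(t)\neq\emptyset$, there is an interval $I$ on which $|u|+|\ln\theta|$ passes from $1/4$ to $1/8$ and stays between these values. Then \eqref{pw} gives $1\ls(D\int_Iv)^{1/2}\ls D^{1/2}$. If $\theta_M>4$, the same argument on an interval where $\theta$ passes from $\theta_M$ to $\theta_M/2$ gives $\beta(\theta_M)\ls D$. These facts imply \eqref{bad}. \eop

Finally we fix some notation for functions of two states. On the half-plane of states $U=(u,\theta)$ we use the metric $du^2/\theta+d\theta^2/\theta^2$. For a vector $X$ at $U$ we put $|X|_\theta=|X_1|/\sqrt\theta+|X_2|/\theta$. Let
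\[
\varpi(U,\bar U)=\varpi_0\Big(\frac{(u-\bar u)^2+(\theta^{1/2}-\bar\theta^{1/2})^2}{(\theta\bar\theta)^{1/2}}\Big),
\]
where $\varpi_0$ is smooth, equals $1$ near $0$ and vanishes on $[1,\infty)$. On the support of $\varpi$ we have $\bar\theta\approx\theta$ and $|u-\bar u|\ls\sqrt\theta$. A $C^2$ function $\Phi(U,\bar U)$ supported there \emph{has size $W$} if
\[
|\partial_{u,\bar u}^{\,k}\,\partial_{\theta,\bar\theta}^{\,l}\Phi|\ls W\,\theta^{-k/2-l}\qquad\text{for }k+l\le2 .
\]
Thus $\varpi$ has size $1$ and $(u-\bar u)\varpi$ has size $\sqrt\theta$. In double integrals over $(x,y)$, a bar denotes the value at $y$.

\section{Uniform bounds of $v(x,t)$}

We first strengthen \eqref{ent} away from equilibrium. Fix smooth functions $\chi_0(u,\theta)$ and $\chi_1(\theta)$ with values in $[0,1]$. The function $\chi_0$ is even in $u$, vanishes for $|u|+|\ln\theta|\le1/4$ and equals $1$ for $|u|+|\ln\theta|\ge1/2$. The function $\chi_1$ vanishes for $\theta\le2$ and equals $1$ for $\theta\ge3$. Put
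\[
j=1-\eta\in[\tfrac12,1),\qquad\cG=\chi_1^4\theta^j\cF,\qquad\cE=\cD+\chi_0^4P+\cG .
\]

\begin{lemma}\label{lbony}
It holds that $\displaystyle\int_0^{T^*}\!\!\int\cE\,dt\le C$.
\end{lemma}
\pf \emph{Step 1.} Let $(i,\chi)$ be either $(0,\chi_0)$ or $(j,\chi_1)$. We claim that for $T<T^*$
\be\label{bony}
\Big|\int_0^T\!\!\int\chi^4\theta^i\frac\sigma\beta\,dt\Big|\ls1+\Big(\int_0^T\!\!\int\chi^4(1+\theta)^i\cF\,dt\Big)^{1/2}.
\ee
Extend the solution to $\R$ and define
\[
B(t)=\iint_{\R^2}K\,\Phi(U,\bar U)\,dxdy,\qquad K=\frac{\operatorname{sgn}(x-y)}{(a\bar a)^{1/2}},\qquad
\Phi=(u-\bar u)\frac{\theta^i}{\beta(\theta)}\Big(\frac{2\chi\bar\chi}{\chi+\bar\chi}\Big)^4\varpi .
\]
The function $\Phi$ has size $\min\{\chi,\bar\chi\}^2\theta^{i+1/2}/\beta$. For fixed $x$, the points $y$ that contribute satisfy $|y|\in\Omega_*(t)$ and $\bar\theta\approx\theta$. By \eqref{bad} they form a set of measure $\ls(1+\theta)^{-1}$. So the size of $\Phi$, integrated in $y$, is
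\be\label{gain}
\ls\chi^2(1+\theta)^{i-1/2},
\ee
by \eqref{coef}. The same holds with $x$ and $y$ exchanged. In particular $|B|\ls1$.

Write the equations as $U_t=F_x+G$, with
\[
F=(a\sigma,\ a\kappa\theta_r/c_v),\qquad G=(-a_x\sigma-2ae\mu_x,\ S/c_v).
\]
We have $|a_x|\ls v$ and $a_t=ae$. Hence $|K|\le1$, $|K_t|\ls|u|+|\bar u|$, and $|K_x|\ls v/a$ off the diagonal. By \eqref{pw},
\[
|F|_\theta|U_x|_\theta+\frac va|F|_\theta+|G|_\theta\ls\cF^{1/2}(\cD+v\beta)^{1/2}.
\]
Differentiate $B$ and integrate the flux terms by parts. On the diagonal, $\Phi_U=-\Phi_{\bar U}=(\chi^4\theta^i/\beta,0)$. So the jump of $K$ contributes $-4\int_\R\chi^4\theta^i\sigma/\beta$. By \eqref{gain} and \eqref{bad}, all the other terms together are
\[
\ls\int_{\Omega_*(t)}\Big(|u|(1+\theta)^{1/2}+\chi^2(1+\theta)^{i/2}\cF^{1/2}(\cD+v\beta)^{1/2}\Big)\ls D+D^{1/2}\Big(\int\chi^4(1+\theta)^i\cF\Big)^{1/2}.
\]
Integration in time gives \eqref{bony}.

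\emph{Step 2.} Take $i=0$. We have $P=d-\sigma/\beta$, $|d|\ls(\cD P)^{1/2}$ and $\cF\ls\cD+P$. Thus $X=\int_0^T\!\int\chi_0^4P\,dt$, which is finite, satisfies $X\ls1+X^{1/2}$. Hence $X\ls1$.

\emph{Step 3.} Substituting $d=\sigma/\beta+P$ in $S$ gives
\[
S=v\,\cQ(\sigma/\beta,e)+\frac{R\theta}\beta(\sigma-4\mu e).
\]
Multiply the temperature equation by $\varphi=\chi_1^4\theta^{j-1}$. The primitive of $\varphi$ is $\ls\theta$ and vanishes for $\theta\le2$, so its integral over $\Omega$ is bounded. Also $-\varphi'=(1-j)\chi_1^4\theta^{j-2}$, up to a term supported in $2\le\theta\le3$ whose contribution is controlled by $\cD$. Therefore
\be\label{hot}
\int_0^T\!\!\int\cG\,dt\ls1+\Big|\int_0^T\!\!\int\chi_1^4\theta^j\frac\sigma\beta\,dt\Big|+\int_0^T\!\!\int\chi_1^4\theta^j|u|\,dt .
\ee
By \eqref{bad}, $\theta_M^{j/2}\ls1+\int_{\{\theta>3\}}\theta^{j/2-1}|\theta_x|\ls1+(\int\cG)^{1/2}$. Since $0\le j-1/2\le j/2$, it follows that
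\[
\int\chi_1^4\theta^j|u|\ls\theta_M^{j/2}\int_{\Omega_*(t)}\sqrt\theta\,|u|\ls D+D^{1/2}\Big(\int\cG\Big)^{1/2}.
\]
With \eqref{bony} for $i=j$, the right side of \eqref{hot} is $\ls1+(\int_0^T\!\int\cG\,dt)^{1/2}$. This proves the lemma. \eop

The next lemma is the central estimate. Put
\[
Z_{s,t}(x)=\int_s^t\frac\sigma\beta(x,\tau)\,d\tau .
\]

\begin{lemma}\label{lkey}
Let $0<\delta\le10^{-2}$, let $J\subset\overline\Omega$ be a closed interval of length $\sqrt\delta$, and let $0\le s<t<T^*$. Assume that
\be\label{boot}
v(x,\tau)\le10\,v(y,\tau)\qquad\text{whenever }|x-y|\le\delta,
\ee
for $x,y\in J$ and $\tau\in[s,t]$. Put $\varepsilon=\int_s^t\!\int_\Omega\cE\,d\tau$ and $\Pi=\int_s^t\!\int_JP\,d\tau$. Then, for $x_1,x_2\in J$ with $|x_1-x_2|\le\delta$,
\be\label{key}
|Z_{s,t}(x_1)-Z_{s,t}(x_2)|\le C\big(\delta^{1/4}+\varepsilon+(\varepsilon\Pi)^{1/2}\big),
\ee
where $C$ does not depend on $\delta,J,s,t$.
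\end{lemma}
\pf Let $a_0=(1+\min J)^{(n-1)/n}\ge1$. By \eqref{jen}, $a\approx a_0$ on $J$. In this proof the state is $U=(w,\theta)$, where $w=a_0u/a$. It satisfies
\[
U_t=F_x+G-(ew,0),\qquad F=(a_0\sigma,\ a\kappa\theta_r/c_v),\qquad G=(-2a_0e\mu_x,\ S/c_v).
\]
Since $w_x=a_0a^{-2}v(u_r-e)$, we obtain as in \eqref{pw}
\be\label{FG}
|F|_\theta\ls a_0\Big(\frac{\beta\cF}v\Big)^{1/2},\qquad|U_x|_\theta\ls\frac1{a_0}\Big(\frac{v\cD}\beta\Big)^{1/2},\qquad|G|_\theta\ls(\cF\cD)^{1/2}.
\ee
Let $W=(1+\theta)^{1/2-\eta}$, so that $W^2\le W(1+\theta)^{1/2}=(1+\theta)^j$. By the definition of $\cE$,
\be\label{WF}
(1+\theta)^j\cF\ls\cE+P,\qquad(1+\theta)^jv\beta\Big(\frac{e^2}\theta+\frac{\theta_r^2}{\theta^2}\Big)\ls\cE .
\ee
For an interval $I\subset J$, and for a Lipschitz function $k$ on $\R$ supported in $J$, put
\[
\begin{gathered}
N(I)=\int_I\big(W|_{\tau=s}+W|_{\tau=t}\big)+\int_s^t\!\!\int_I\cE\,d\tau+\Big(\int_s^t\!\!\int_I\cE\,d\tau\int_s^t\!\!\int_IP\,d\tau\Big)^{1/2},\\
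\mathcal T(k)=\int_s^t\!\!\int k'\gamma\sigma\,d\tau .
\end{gathered}
\]
By \eqref{jen}, $N(J)$ is bounded by the right side of \eqref{key}. If intervals $I_l\subset J$ have bounded overlap, then $\sum_lN(I_l)\ls N(J)$ by the Cauchy--Schwarz inequality.

\emph{Step 1.} Call $k$ a \emph{link on $I$} if it is supported in an interval $I\subset J$ with $|I|\le3\delta$, and
\[
\int k=0,\qquad|k|\ls1,\qquad|k'|\ls|I|^{-1}.
\]
We show that
\be\label{link}
|\mathcal T(k)|\ls N(I)\qquad\text{for every link $k$ on $I$.}
\ee
Let $\nu$ be the tent function on $I$ with integral $1$, and define
\[
\Psi(\tau)=\iint k(x)\nu(y)\,\Phi(U,\bar U)\,dxdy,\qquad\Phi=(w-\bar w)\,\gamma(\theta)\,\varpi(U,\bar U).
\]
By (H2), $\Phi$ has size $W$, so $|\Psi|\ls\int_IW$. Note that $\Phi_{\bar w}=-\Phi_w$. Integration by parts gives
\[
\begin{aligned}
\Psi'={}&-\iint k'\bar\nu\,\Phi_U\cdot F-\iint k\bar\nu'\,\Phi_{\bar U}\cdot\bar F\\
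&+\iint k\bar\nu\,\big(\Phi_U\cdot G-\Phi_{UU}U_x\cdot F+\Phi_{\bar U}\cdot\bar G-\Phi_{\bar U\bar U}\bar U_y\cdot\bar F\big)\\
&-\iint k\bar\nu\,\Phi_w\,(ew-\bar e\bar w)\ =:\ I_1+I_2+I_3+I_4 .
\end{aligned}
\]

In $I_1$ replace $\Phi_U(U,\bar U)$ by $\Phi_U(U,U)=(\gamma,0)$. The result is $-a_0\int k'\gamma\sigma$. In $I_2$ replace $\Phi_{\bar U}(U,\bar U)$ by $\Phi_{\bar U}(\bar U,\bar U)$. The result is $0$, because $\int k=0$. To estimate the errors, note that
\[
\big|\big(\Phi_U(U,\bar U)-\Phi_U(U,U)\big)\cdot F\big|\ls W|F|_\theta\min\{1,\operatorname{dist}(U,\bar U)\}.
\]
Follow the curve $U(\cdot,\tau)$ from $x$ towards $y$ until it leaves the unit ball about $U(x,\tau)$. On this arc $\beta$ is comparable to its value at $x$. Hence \eqref{FG} gives
\[
\min\{1,\operatorname{dist}(U,\bar U)\}\ls\frac1{a_0\,\beta(\theta(x,\tau))^{1/2}}\int_I(v\cD)^{1/2}.
\]
The same bounds hold with $x$ and $y$ exchanged. By \eqref{boot}, all values of $v$ on $I$ are comparable. So both errors are
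\[
\ls\frac1{|I|}\int_IW\Big(\frac\cF v\Big)^{1/2}\int_I(v\cD)^{1/2}\ls\Big(\int_IW^2\cF\int_I\cD\Big)^{1/2}\ls\Big(\int_I(\cE+P)\int_I\cE\Big)^{1/2}.
\]
By \eqref{FG}, $|I_3|\ls\int_IW(\cF\cD)^{1/2}$, which has the same bound.

The term $I_4$ vanishes for $n=1$. For $n\ge2$ we have $ew=(n-1)a_0^{-1}r^{n-2}w^2$, and $|r-\bar r|\ls\delta v$ by \eqref{boot}. Thus
\[
|ew-\bar e\bar w|\ls|w-\bar w|\,(|e|+|\bar e|)+ve^2 .
\]
On the support of $\Phi$ we have $|\Phi_w|\ls W/\sqrt\theta$ and $|w-\bar w|\ls\sqrt\theta$. Since $\sqrt\theta/\beta\ls(1+\theta)^{1/2}$, \eqref{WF} gives
\[
|I_4|\ls\int_I\Big(W|e|+\frac{Wve^2}{\sqrt\theta}\Big)\ls\int_I\big((\cE P)^{1/2}+\cE\big).
\]
Integrating in time and dividing by $a_0$, we get \eqref{link}.

\emph{Step 2.} Let $\nu_J$ be the tent function on $J$ with integral $1$, and let $k=h\nu_J$ with $0<h\le\delta$. We show that
\be\label{anchor}
|\mathcal T(h\nu_J)|\ls N(J).
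\ee
Since $|J|=\sqrt\delta$, we have $|k|+|k'|\ls1$. Choose a smooth function $\chi_*(w,\theta)$, compactly supported in the half-plane, that equals $1$ near all the states with $|u|+|\ln\theta|\le1/2$. This can be done independently of $J$, since $|w|\approx|u|$. Put $\Phi^*=w\gamma(\theta)\chi_*$. Then
\[
\frac d{d\tau}\int k\Phi^*=-\int k'\big(a_0\Phi^*_w\sigma+\Phi^*_\theta F_2\big)+\int k\big(\Phi^*_U\cdot G-\Phi^*_{UU}U_x\cdot F-\Phi^*_wew\big).
\]
On the support of $\Phi^*$ we have $\theta\approx1$ and $|w|\ls1$. There
\[
a_0^{-1}|F_2|+|ew|\ls(\cD P)^{1/2},\qquad|G|+|U_x||F|\ls\cD+(\cD P)^{1/2}.
\]
The difference $\Phi_w^*-\gamma$ is $O(1/\beta)$, and it vanishes unless $\chi_0=1$. Hence
\[
|(\Phi_w^*-\gamma)\sigma|\ls\chi_0^4(|d|+P)\ls(\cD P)^{1/2}+\cE .
\]
Finally $|\int k\Phi^*|\ls|J|$. Integration in time gives \eqref{anchor}.

\emph{Step 3.} We decompose the indicator function of $[x_1,x_2]$ into links and the function $h\nu_J$. By passing through a third point of $J$ if necessary, we may assume that $h=x_2-x_1\in[\delta/2,\delta]$.

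Take the grid in $(x_1,x_2)$ that consists of the midpoint and the points at distance $2^{-l}h$, $l\ge2$, from an endpoint. Let $(\phi_l)_{l\in\mathbb Z}$ be the partition of unity by hat functions on this grid, with $\phi_0$ centered at the midpoint. Put $\nu_l=\phi_l/\int\phi_l$, and $m_l=\sum_{i\ge l}\int\phi_i$ for $l\ge1$. The functions
\[
m_{l+1}(\nu_{l+1}-\nu_l),\qquad m_{l+1}(\nu_{-l-1}-\nu_{-l}),\qquad l\ge0,
\]
are links on intervals with bounded overlap. Their sum over $0\le l<M$ is $k_M-h\nu_0$, where
\[
k_M=\sum_{|l|<M}\phi_l+m_M(\nu_M+\nu_{-M}).
\]
The derivatives $k_M'$ converge weakly, as measures, to the unit mass at $x_1$ minus the unit mass at $x_2$. The function $x\mapsto\int_s^t\gamma\sigma\,d\tau$ is continuous. So \eqref{link} gives
\[
\Big|\int_s^t\big(\gamma\sigma(x_1,\tau)-\gamma\sigma(x_2,\tau)\big)d\tau-\mathcal T(h\nu_0)\Big|\ls N(J).
\]

Next divide $J$ into an even number of equal intervals with length in $[\delta/2,\delta]$. Let $\psi_l$ be the hat functions at the interior nodes, normalized to have integral $1$. Then $\nu_J$ is a convex combination of the $\psi_l$. Choose $l_0$ such that the support of $\psi_{l_0}$ meets $[x_1,x_2]$. Summation by parts gives
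\[
h\nu_0-h\nu_J=h(\nu_0-\psi_{l_0})+\sum_lb_l(\psi_{l+1}-\psi_l),\qquad|b_l|\le h .
\]
The terms on the right are again links on intervals with bounded overlap. By \eqref{link} and \eqref{anchor},
\be\label{gam}
\Big|\int_s^t\big(\gamma\sigma(x_1,\tau)-\gamma\sigma(x_2,\tau)\big)d\tau\Big|\ls N(J).
\ee

\emph{Step 4.} Since $1/\beta=\gamma+g_\infty$, it remains to treat $g_\infty\sigma$. Integrate
\[
\sigma_x=(u/a)_t+2e\mu_x+eu/a
\]
over $[x_1,x_2]\times[s,t]$. By \eqref{ent}, $\int_J|u|\ls\delta^{1/4}$. Since $g_\infty\le1/\beta$ and $j\ge1/2$, \eqref{WF} gives $g_\infty|e\mu_x|\ls v|e\theta_r|/\theta\ls\cE$. Finally,
\[
\int_J|eu|\ls\int_J|e|+\int_{\Omega_*(\tau)}u^2\ls\int_J(\cD P)^{1/2}+D .
\]
Together with \eqref{gam}, this proves \eqref{key}. \eop

\begin{lemma}\label{lv}
It holds that $C^{-1}\le v\le C$ on $\overline\Omega\times[0,T^*)$.
\end{lemma}
\pf Let $\varepsilon_0>0$ be a small constant, fixed below. By Lemma \ref{lbony} there is $t_1\in(0,T^*)$ with $\int_{t_1}^{T^*}\!\int\cE\,dt\le\varepsilon_0$. The function $\ln v(\cdot,t_1)$ is uniformly continuous. So we can choose $\delta\le\min\{\varepsilon_0^2,10^{-2}\}$ such that $v(x,t_1)\le2v(y,t_1)$ for $|x-y|\le\delta$.

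Suppose that \eqref{boot} holds on $\overline\Omega\times[t_1,T]$. We show that it then holds there with $9$ in place of $10$. Fix $t\in[t_1,T]$ and $x,y$ with $|x-y|\le\delta$. Let $J$ be an interval of length $\sqrt\delta$ that contains both points.

\emph{Local representation.} Put $f=R\theta/\beta=vP$ and $A_{s,t}(x)=\int_s^tP(x,\tau)d\tau$. From $v_t=v\sigma/\beta+f$ we obtain, as in \cite{KS,J2},
\be\label{rep}
v(x,t)=v(x,s)\exp Z_{s,t}(x)+\int_s^tf(x,\tau)\exp Z_{\tau,t}(x)\,d\tau ,
\ee
and also
\be\label{rep2}
v(x,t)=v(x,s)\exp\big(Z_{s,t}(x)+A_{s,t}(x)\big).
\ee
Let $s$ be the smallest number in $[t_1,t]$ with $A_{s,t}(y)\le2$.

\emph{Oscillation of $Z$.} Fix $\tau\in[s,t]$. Let $\omega$ be the supremum of $|Z_{\tau,t}(x_1)-Z_{\tau,t}(x_2)|$ over $x_1,x_2\in J$ with $|x_1-x_2|\le\delta$. By \eqref{rep2} and \eqref{boot}, $A_{\tau,t}$ changes by at most $2\ln10+\omega$ between two such points. Every point of $J$ is reached from $y$ in at most $\delta^{-1/2}+1$ such steps. Therefore
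\[
\Pi=\int_JA_{\tau,t}\le\sqrt\delta\,\Big(2+(\delta^{-1/2}+1)(2\ln10+\omega)\Big)\ls1+\omega .
\]
Lemma \ref{lkey} now gives $\omega\ls\varepsilon_0^{1/2}(1+\omega)^{1/2}$. Hence $\omega\le\ln2$ if $\varepsilon_0$ is small, and so
\be\label{ZZ}
\exp Z_{\tau,t}(x)\le2\exp Z_{\tau,t}(y)\qquad(s\le\tau\le t).
\ee

\emph{Comparison of $v(x,t)$ with $v(y,t)$.} If $s=t_1$, the first term in \eqref{rep} is at most $4v(y,t)$, by the choice of $\delta$, \eqref{ZZ} and \eqref{rep2}. If $s>t_1$, then $A_{s,t}(y)=2$, and this term is at most $20\exp(-2)\,v(y,t)\le4v(y,t)$.

By \eqref{pw}, $|(\sqrt f)_x|\ls(fv\cD/\beta)^{1/2}$, and $f/\beta\ls1+\theta$ by \eqref{coef}. Using \eqref{jen} and \eqref{boot}, we find
\[
f(x,\tau)\le2f(y,\tau)+CD(\tau)\,v(y,\tau).
\]
By \eqref{rep2}, $v(y,\tau)\exp Z_{\tau,t}(y)\le v(y,t)$. By \eqref{ZZ}, and \eqref{rep} at the point $y$, the integral in \eqref{rep} is therefore at most $(4+C\varepsilon_0)v(y,t)$. Altogether,
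\[
v(x,t)\le(8+C\varepsilon_0)\,v(y,t)\le9v(y,t)
\]
if $\varepsilon_0$ is small. The conditions on $\varepsilon_0$ do not involve $t_1$, $\delta$ or $T$.

By continuity, \eqref{boot} holds on all of $\overline\Omega\times[t_1,T^*)$. Thus $v(x,t)$ is comparable to its average over $[x,x+\delta]$, which is bounded above and below by \eqref{jen}. On $[0,t_1]$ the bounds hold because the solution is strong. \eop

From now on $t_1$ and $\delta$ are fixed, and we use $v\approx1$ without comment.

\section{Uniform bounds of $\theta(x,t)$}

By Lemma \ref{lbad} and \eqref{ent}, the set of times with $\Omega_*(t)\ne\emptyset$ has finite measure. Hence there is $\tau_0$ with the following property. For each $t<T^*$ there is $s\in[0,t]$ with $t-s\le\tau_0$ such that $s=0$ or $\Omega_*(s)=\emptyset$. In both cases
\be\label{start}
\sup_x\big(|u|+|\ln\theta|\big)(x,s)\le C .
\ee
It is therefore enough to estimate the solution on such intervals $[s,t]$; compare \cite{WZh}.

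\begin{lemma}\label{lu}
There is a constant $E_0$ such that, on $\overline\Omega\times[0,T^*)$,
\be\label{ub}
\theta\ge c,\qquad\int(E-E_0)_+^2\le C,\qquad|u|\le C .
\ee
\end{lemma}
\pf \emph{Step 1.} By \eqref{coef}, $S\ge-C\theta^2/\beta$, and this is $\ge-C\theta^{3/2}$ where $\theta\le1$. Let $m'=-C_1m^{3/2}$ with $C_1$ large and $m(s)=\min\{1/2,\inf\theta(\cdot,s)\}$. Testing the temperature equation with $(m-\theta)_+$ shows that $\theta\ge m$ on $[s,t]$. Hence $\theta\ge c$ and $\beta\ge c$.

\emph{Step 2.} Choose $E_0\ge2c_v$ so large that $E(\cdot,s)\le E_0$ whenever \eqref{start} holds. Following \cite{KS}, we test the equations \eqref{cons} with $u^3$ and $(E-E_0)_+$:
\[
\begin{aligned}
\dt\int u^4+c\int\beta u^2u_r^2&\ls\int(\beta u^4+\theta^2u^2),\\
\dt\int(E-E_0)_+^2+c\int_{\{E>E_0\}}\beta\theta_r^2&\ls\int(\beta u^2u_r^2+\beta u^4+\theta^2u^2).
\end{aligned}
\]
By \eqref{pw} and \eqref{bad}, $\sqrt{\theta_M}\ls1+\int_{\Omega_*}|\theta_x|/\sqrt\theta\ls1+D^{1/2}$. So $\theta_M+\beta(\theta_M)\ls1+D$. Also $\theta u^2\ls u^2+u^4+(E-E_0)_+^2$. For a large constant $M$, the function $Y=\int((E-E_0)_+^2+Mu^4)$ thus satisfies
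\[
Y'+c\int_{\{E>E_0\}}\beta\theta_r^2\ls(1+D)(1+Y).
\]
Gronwall's inequality bounds $Y$ on $[s,t]$, and it bounds the time integral of the second term.

If $\theta_M$ is large, the set $\{\theta>\theta_M/2\}$ lies in $\{E>E_0\}$ and has measure $\ls\theta_M^{-2}$. The temperature varies by $\theta_M/2$ on this set. Hence
\[
\beta(\theta_M)\,\theta_M^4\ls1+\int_{\{E>E_0\}}\beta\theta_r^2 .
\]
Since $\beta$ grows at most polynomially, $V=\beta(\theta_M)+\theta_M^2$ is bounded in $L^q(s,t)$ for some $q>1$.

\emph{Step 3.} For $k\ge1+\sup|u(\cdot,s)|$, test the first equation in \eqref{cons} with $\phi=(u-k)_+$:
\[
\dt\|\phi\|^2+c\|\phi_x\|^2\ls\int_{\{u>k\}}(\beta u^2+\theta^2)\ls V\big(\|\phi\|^2+k^2|\{u>k\}|\big).
\]
Let $q'=q/(q-1)$ and $M(k)=\int_s^t|\{u>k\}|^{q'}d\tau$. By the inequalities of Gronwall and H\"older,
\[
\sup_{[s,t]}\|\phi\|^2+\int_s^t\|\phi_x\|^2d\tau\ls k^2M(k)^{1/q'}.
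\]
With $m=4+2q'$, the Gagliardo--Nirenberg inequality reads $\|\phi\|_{m/q'}^m\ls\|\phi\|^{m-2}\|\phi_x\|^2$. It follows that
\[
(h-k)^mM(h)\ls k^mM(k)^{1+2/q'}\qquad(h>k).
\]
By \eqref{ent}, $M(k)\ls k^{-2q'}$. For a large fixed $k$, iteration along the levels $k(2-2^{-l})$ gives $M(2k)=0$. The same argument applies to $-u$. \eop

For the upper bound we need two facts about linear equations with measurable coefficients. Write $Q_\ell=(-\ell,\ell)\times(-\ell^2,0]$.
\begin{itemize}
\item[(F1)] \cite[Chapter III, Theorem 10.1]{LSU}. Let $u$ be a weak solution of $u_\tau=(Au_y+f_1)_y+f_2$ in $Q_1$, with $A\approx1$, $|u|+|f_1|\ls1$ and $|f_2|\ls1+|u_y|$. Then $\osc_{Q_\ell}u\ls\ell^{\alpha_*}$ for $\ell\le1$, with some $\alpha_*\in(0,1)$.
\item[(F2)] \cite{A}. If $B\approx1$, the Dirichlet Green function $\Gamma$ of $\partial_\tau-\partial_yB\partial_y$ on $(-8,8)$ satisfies $0\le\Gamma(0,0;y,\tau)\ls(|y|+|\tau|^{1/2})^{-1}$. For each $\tau_1>0$, it satisfies $\Gamma(0,0;y,\tau)\ge c(\tau_1)>0$ when $|y|\le4$ and $-16\le\tau\le-\tau_1$.
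\end{itemize}
All constants in (F1) and (F2) depend only on the bounds assumed there.

\begin{lemma}\label{lth}
It holds that $\theta\le C$ on $\overline\Omega\times[0,T^*)$. Moreover, for $t_1\le t<T^*$,
\be\label{hol}
|u(x,t)-u(y,t)|\ls|r(x,t)-r(y,t)|^{\alpha_*}.
\ee
\end{lemma}
\pf Let $T<T^*$, and let $\Theta$ be the maximum of $\theta$ on $\overline\Omega\times[0,T]$. Suppose that $\Theta$ is large. Then it is attained at a point $(x_*,t_*)$ with $t_*>t_1$. Extend the solution to $\R$. For $0<h\le1/\Theta$ introduce
\[
x=x_*+h(1+x_*)^{(n-1)/n}y,\qquad t=t_*+\frac{h^2\tau}{\beta(\Theta)},\qquad\vartheta=\frac\theta\Theta,\qquad b=\frac{\beta(\theta)}{\beta(\Theta)}.
\]
On $Q_{16}$ we have $t>0$ and $a\approx(1+x_*)^{(n-1)/n}$. Also $\vartheta\le1=\vartheta(0,0)$ and $b\le1$, and $b\approx1$ where $\vartheta\ge1/4$. By \eqref{eq}, \eqref{cons} and \eqref{ub},
\be\label{resc}
\begin{aligned}
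u_\tau&=(Au_y+f_1)_y+f_2,&&A\approx b,\quad f_1^2\ls b,\quad|f_2|\ls1+b|u_y|,\\
\vartheta_\tau&=(B\vartheta_y)_y+\tilde S,&&B\approx b,\quad|\tilde S|\ls\Theta^{-1}(1+bu_y^2),\quad\tilde S\ge-C .
\end{aligned}
\ee
We claim that, if $\Theta$ exceeds a fixed constant,
\be\label{claim}
\vartheta\ge1/2\ \text{ on }Q_1\qquad\Longrightarrow\qquad\vartheta\ge1/2\ \text{ on }Q_2 .
\ee

\emph{Step 1.} Assume that $\vartheta\ge1/2$ on $Q_1$. Then (F1) applies to $u$ on $Q_1$. Since $u$ is bounded, $\osc_{Q_\ell}u\ls\ell^{\alpha_*}$ for all $\ell\le16$. Test the first equation of \eqref{resc} with $u-u(0,0)$ times the square of a cutoff. This gives
\[
\iint_{Q_\ell}bu_y^2\ls\ell\,(\osc_{Q_{2\ell}}u)^2+\ell^3\qquad(\ell\le8).
\]
Hence $\iint_{Q_\ell}|\tilde S|\ls\Theta^{-1}\ell^{1+2\alpha_*}$.

\emph{Step 2.} Let $\tilde B=B$ where $\vartheta>1/2$, and $\tilde B=1$ elsewhere. Then $\tilde B\approx1$. The function $\zeta=\min\{1-\vartheta,1/2\}$ is nonnegative, vanishes at $(0,0)$, and satisfies
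\[
\zeta_\tau-(\tilde B\zeta_y)_y\ge-|\tilde S| .
\]
Let $\Gamma$ be the Green function for $\tilde B$. By comparison, (F2) and Step 1, for $-16\le\tau<0$,
\[
\int_{-8}^8\Gamma(0,0;y,\tau)\,\zeta(y,\tau)\,dy\le\iint_{Q_8}\Gamma|\tilde S|\ls\sum_{\ell=8,4,2,\dots}\frac1\ell\iint_{Q_\ell}|\tilde S|\ls\frac1\Theta .
\]
The lower bound in (F2) gives $|\{\vartheta<3/4\}\cap Q_4|\le8\tau_1+C(\tau_1)/\Theta$. So this measure is as small as we please when $\Theta$ is large.

\emph{Step 3.} Put $k_l=\frac12+2^{-l-2}$, $\ell_l=2+2^{1-l}$ and $M_l=|\{\vartheta<k_l\}\cap Q_{\ell_l}|$. Let $\xi_l$ be a standard cutoff between $Q_{\ell_{l+1}}$ and $Q_{\ell_l}$. Testing the second equation of \eqref{resc} with $\xi_l^2(k_l-\vartheta)_+$ gives
\[
\sup_\tau\int\xi_l^2(k_l-\vartheta)_+^2\,dy+\iint_{\{\vartheta<k_l\}}\xi_l^2B\vartheta_y^2\ls4^lM_l .
\]
Thus $\xi_l(k_l-\max\{\vartheta,1/4\})_+$ has squared norm $\ls4^lM_l$ in $L^\infty_\tau L^2_y\cap L^2_\tau H^1_y$, and this space embeds in $L^6$. It follows that $M_{l+1}\ls2^{12l}M_l^3$. By Step 2, $M_0$ is small, so $M_l\to0$. This proves \eqref{claim}.

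By continuity, $\vartheta\ge1/2$ on $Q_1$ when $h$ is small enough. By \eqref{claim} we may double $h$ as long as $h\le1/\Theta$. Hence $\theta(\cdot,t_*)\ge\Theta/2$ on $[x_*,x_*+1/\Theta]$. Then $\int(E-E_0)_+^2\ge c\,\Theta$, and \eqref{ub} shows that $\Theta\le C$.

Finally, repeat the change of variables about an arbitrary point with $t\ge t_1$, taking for $\Theta$ a fixed upper bound of $\theta$ and for $h$ a small fixed number. Now $b\approx1$ everywhere, and (F1) gives \eqref{hol}. \eop

\section{Estimates on derivatives}

In this section $t_1\le t<T^*$. We know that $v,\theta,\beta,\kappa\approx1$ and $|u|\ls1$. Put
\[
\Xi=|u_r|+|e|,\qquad N=\int\Xi^2(\Xi^2+\theta_r^2),\qquad A=\|u_t\|^2+\|\theta_t\|^2+\|v_r\|^2 .
\]
Then $D\approx\|\Xi\|^2+\|\theta_r\|^2$.

\begin{lemma}\label{lint}
For every $\varepsilon>0$,
\be\label{int}
N\le\varepsilon A+C(\varepsilon)D,\qquad\|u_{rr}\|^2+\|\theta_{rr}\|^2\ls A+D .
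\ee
\end{lemma}
\pf Let $X=A+N+D$ and $\hat\kappa=\int_1^\theta\kappa$. The equations \eqref{eq} give
\be\label{dr}
\beta d_r=\frac{u_t}v+2e\mu_r+p_r-\beta_rd,\qquad\hat\kappa_{rr}=\frac{c_v\theta_t-S}v-\frac{n-1}r\hat\kappa_r .
\ee
Since $|e_r|\ls\Xi$, we get $\|u_{rr}\|^2+\|\hat\kappa_{rr}\|^2\ls X$. On an interval $I$ of length $h\le1$ in the variable $r$, the Gagliardo--Nirenberg inequality states that
\[
\int_I\phi_r^4\,dr\ls(\osc_I\phi)^2\int_I(\phi_{rr}^2+h^{-2}\phi_r^2)\,dr .
\]
We have $dx\approx r^{n-1}dr$, and $r^{n-1}$ is comparable to a constant on $I$. So we may sum over a partition of $(1,\infty)$. With $\phi=\hat\kappa$ and $h=1$, this gives $\|\theta_r\|_4^4\ls X$, and hence $\|\theta_{rr}\|^2\ls X$. With $\phi=u$ and \eqref{hol}, it gives $\|\Xi\|_4^4\ls h^{2\alpha_*}X+C(h)D$. Therefore
\[
N\le\|\Xi\|_4^4+\|\Xi\|_4^2\|\theta_r\|_4^2\ls h^{\alpha_*}X+C(h)D .
\]
Taking $h$ small proves \eqref{int}. \eop

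\begin{lemma}\label{lder}
It holds that
\be\label{der}
\sup_{t_1\le t<T^*}\|(v_r,u_r,\theta_r)\|^2+\int_{t_1}^{T^*}\big(A+\|u_{rr}\|^2+\|\theta_{rr}\|^2\big)dt\le C .
\ee
\end{lemma}
\pf Multiply the temperature equation by $\hat\kappa_t=\kappa\theta_t$. Since $(a^2/v)_t=(2e-d)a^2/v$ and $|S|\ls\Xi+\Xi^2$, we obtain
\be\label{d1}
\dt\int v\kappa^2\theta_r^2+c\|\theta_t\|^2\ls D+N .
\ee

Multiply the momentum equation by $u_t$ and integrate the term $a(\beta d)_xu_t$ by parts. We have $(au_t)_x=(vd)_t-(aeu)_x$, where $|(aeu)_x|\ls\Xi^2$. Also $|(\beta/v)_t|\ls|\theta_t|+\Xi$. Hence
\be\label{d2}
\dt\int\beta vd^2+c\|u_t\|^2\ls\|v_r\|^2+\|\theta_t\|^2+D+N .
\ee

For $v_r=a(\ln v)_x$ we divide the momentum equation by the viscosity, as in \cite{WZh}. We have $(v_r)_t=ev_r+ad_x$, so \eqref{dr} gives
\[
(v_r)_t+Pv_r=\frac{u_t}\beta+ev_r+O\big(|\theta_r|+|\theta_r|\,\Xi\big).
\]
Multiply by $v_r$ and use
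\[
\int\frac{u_tv_r}\beta=\dt\int\frac{uv_r}\beta-\int uv_r\Big(\frac1\beta\Big)_t-\int\frac{uev_r}\beta+\int\Big(\frac{au}\beta\Big)_xd .
\]
The last integral is $O(D)$. Since $\|u\|_\infty^4\ls\|u\|^2\|u_x\|^2\ls D$, the terms $\|u\|_\infty\|v_r\|^2$ and $\|u\|_\infty^2\|v_r\|^2$ are at most $\varepsilon\|v_r\|^2+C(\varepsilon)D\|v_r\|^2$. As $P\approx1$, we arrive at
\be\label{d3}
\dt\int\Big(\frac{v_r^2}2-\frac{uv_r}\beta\Big)+c\|v_r\|^2\ls\|\theta_t\|^2+D+N+D\|v_r\|^2 .
\ee

Add $M^2$ times \eqref{d1}, $M$ times \eqref{d3}, and \eqref{d2}, with $M$ large. Let $Y$ be the resulting functional plus a large constant. By \eqref{ent} and $|e|\ls|u|$, we have $Y\approx1+\|(v_r,u_r,\theta_r)\|^2$. By \eqref{int},
\[
Y'+cA\ls DY .
\]
Now \eqref{der} follows from Gronwall's inequality, \eqref{ent} and \eqref{int}. \eop

\section{Proof of Theorem \ref{t2}}

By \eqref{ent}, \eqref{jen} and Lemmas \ref{lv}, \ref{lu}, \ref{lth} and \ref{lder}, the norms of $v-1,u,\theta-1$ in $\cH$ stay bounded on $[0,T^*)$, and $v,\theta$ stay between positive constants. Lemma \ref{lloc} then shows that $T^*=\infty$. Uniqueness is part of Lemma \ref{lloc}, and \eqref{a1} is already proved.

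For \eqref{a2}, note that $a\phi_x=v\phi_r$ and
\[
a^2\phi_{xx}=v^2\phi_{rr}+vv_r\phi_r-(n-1)r^{-1}v^2\phi_r .
\]
For $\phi=u$ or $\theta$ we have $\|v_r\phi_r\|^2\ls\|\phi_r\|_\infty^2\ls\|\phi_r\|^2+\|\phi_{rr}\|^2$. So \eqref{a2} follows from \eqref{ent}, \eqref{der} and the regularity of the solution on $[0,t_1]$.

It remains to prove \eqref{a3}. Let $\phi$ be one of $v-1$, $u$, $\theta-1$. By \eqref{ent}, \eqref{der} and $v_t=vd$, the norms $\|\phi\|$ and $\|\phi_x\|$ are bounded in time, while $\|\phi_x\|$ and $\|\phi_t\|$ belong to $L^2(0,\infty)$. The inequality $\|\psi\|_\infty^2\le2\|\psi\|\|\psi_x\|$, applied to $\phi(t)$ and to $\phi(t)-\phi(s)$, gives
\[
\int_0^\infty\|\phi(t)\|_\infty^4\,dt\le C,\qquad\|\phi(t)-\phi(s)\|_\infty^2\ls|t-s|^{1/2}.
\]
Thus $\|\phi(t)\|_\infty$ is uniformly continuous and its fourth power is integrable, so it tends to zero. This completes the proof. \eop

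\end{document}
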